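\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,booktabs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{citethm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\X}{\mathscr{X}}
\newcommand{\rX}{\widetilde{\mathscr{X}}}
\newcommand{\Cx}{\mathcal{C}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}
\title{Khovanov spectra and cobordisms in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
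We remove the sign ambiguity from the cobordism maps on Khovanov spectra, and
extend these maps to cobordisms in $[0,1]\times S^3$ equipped with a homology
class of paths in the complement. The trefoil shows that this class cannot be
dropped. The reduced spectrum, by contrast, is functorial for pointed cobordisms
in $[0,1]\times S^3$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Lawson, Lipshitz and Sarkar~\cite{LLS22} proved that the Khovanov
spectrum~\cite{LS14,HKK16,LLS20} is functorial, up to homotopy and sign, for
link cobordisms in $I\times\RR^3$, where $I=[0,1]$. Our aim is to remove the sign
and to pass from $\RR^3$ to $S^3=\RR^3\cup\{\infty\}$. Let
$\ell=I\times\{\infty\}$. A \emph{thread} for a cobordism
$\Sigma\subset I\times S^3$ is a homology class, rel endpoints, of paths from
$(0,\infty)$ to $(1,\infty)$ in the complement of $\Sigma$.

\begin{theorem}\label{thm:main}
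Let $\Sigma\subset I\times S^3$ be an oriented cobordism between oriented link
diagrams $L_0$ and $L_1$, and let $\gamma$ be a thread for $\Sigma$. There is a
homotopy class of maps
\[
 \X(\Sigma,\gamma)\colon \X^j(L_0)\to\X^{j-\chi(\Sigma)}(L_1),
\]
with no ambiguity of sign, which depends only on the isotopy class of
$(\Sigma,\gamma)$ in $I\times S^3$ rel boundary. These maps satisfy
\[
 \X(I\times L,[\ell])=\Id,\qquad
 \X(\Sigma',\gamma')\circ\X(\Sigma,\gamma)=\X(\Sigma'\circ\Sigma,\gamma'\circ\gamma).
\]
If $\Sigma\subset I\times\RR^3$ then $\X(\Sigma):=\X(\Sigma,[\ell])$ agrees up to
sign with the map of~\cite{LLS22}.
\end{theorem}

In particular, $\X$ is an honest functor from oriented cobordisms in
$I\times\RR^3$ to the stable homotopy category. Formula~\eqref{eq:thread} gives
the dependence on the thread. One would like there to be no dependence, as is the
case for Khovanov homology. This is false.

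\begin{theorem}\label{thm:trefoil}
Let $K$ be the closure of the braid $(\sigma_1^{-1}\sigma_2^{-1})^2$, a diagram
of the negative trefoil, and let $H$ be the trace of the planar isotopy which
turns $K$ through the angle $\pi$ about the braid axis. Then $H$ is isotopic to
$I\times K$ in $I\times S^3$. However, $\X(H)$ is the identity on $\X^j(K)$ for
$j\neq7$, and is $-\Id\neq\Id$ on the mod~$2$ Moore spectrum $\X^7(K)$.
\end{theorem}

So the maps of~\cite{LLS22} are not invariant under isotopy in $I\times S^3$,
even up to sign. Since $H$ is a planar isotopy, no change to the Reidemeister or
Morse maps can repair this.

The reduced spectrum behaves better. A \emph{pointed cobordism} between pointed
links is an oriented cobordism $\Sigma\subset I\times S^3$, together with a smooth
path $I\to S^3$ from one basepoint to the other whose graph lies in $\Sigma$.
Isotopies are allowed to move the path.

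\begin{theorem}\label{thm:reduced}
The reduced Khovanov spectrum extends to a functor from pointed oriented links
in $S^3$, and isotopy classes of pointed cobordisms in $I\times S^3$, to the
stable homotopy category. On cobordisms of long links it agrees up to sign with
the maps induced by those of~\cite{LLS22}.
\end{theorem}

For Khovanov homology, functoriality in $I\times\RR^3$ up to sign is due to
Jacobsson, Khovanov and Bar-Natan~\cite{Jac04,Kho06,Bar05}. The sign was removed
in~\cite{Cap08,CMW09,Bla10,San21}, and Morrison-Walker-Wedrich~\cite{MWW22}
passed to $S^3$ by showing that the sweep-around move acts trivially. Reduced
homology was treated as a functor on based links by
Baldwin-Hedden-Lobb~\cite{BHL}. For spectra, Krushkal-Wedrich~\cite{KW} refined
Blanchet's oriented model and its elementary maps, but the strongest invariance
theorem we know of is that of~\cite{LLS22}. Invariance of the spectral maps for
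links in $S^3$ is asserted in~\cite[Section 3]{KNO}, as the basis for a spectral
lasagna invariant; Theorem~\ref{thm:trefoil} shows that it does not hold. Two
earlier negative results are similar in spirit. Migdail-Wehrli~\cite{MW} showed
that odd Khovanov homology is not functorial in $I\times S^3$, and
Stoffregen-Willis~\cite{SW} showed that topological Hochschild homology of tangle
spectra is not an invariant of links in $S^1\times S^2$.

We choose signs using Lee's canonical generators, an idea of
Blanchet~\cite{Bla10} which we take in the form given by Sano~\cite{San21}. This
does not require a spectral Lee deformation, because the signs in the two
theories can be compared locally. To pass to $S^3$, we use neck cutting to express
the effect of crossing $\ell$ through two operators, coming from a dotted and an
undotted sphere around infinity. (The same two spheres appear in
Manolescu-Neithalath's computation of the lasagna module of
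$S^2\times D^2$~\cite{MN22}.) Theorem~\ref{thm:trefoil} is a computation with
Steenrod squares, using the group action on the spectrum of a periodic link which
was studied in~\cite{BPS21,SZ}.

The computation has two further consequences. It answers the questions
in~\cite[Remark 7.6]{LLS22}: tubing to a linked sphere can change the map of
spectra, and Gujral-Levine's theorem on split links~\cite{GL} does not lift. It
also gives two slice disks which the spectrum distinguishes and Khovanov homology
does not. We do not address higher homotopy coherence, and we do not know whether
the thread still matters after inverting $2$.

Section~\ref{sec:background} states the results we use. Section~\ref{sec:signs}
fixes the signs, Section~\ref{sec:infinity} proves Theorem~\ref{thm:main}, and
Section~\ref{sec:reduced} proves Theorem~\ref{thm:reduced}.
Section~\ref{sec:computations} proves Theorem~\ref{thm:trefoil} and its
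consequences.

\section{Background and conventions}\label{sec:background}
\emph{Wherein we} collect what is known about the \textsc{spectral cobordism
maps} and about \textsc{Lee's deformation}.

\subsection{Khovanov spectra}
We use the conventions of~\cite{LLS22}. Let $V=\ZZ[X]/(X^2)$. For a diagram with
$N$ crossings, $P$ of them positive, a Khovanov generator at the vertex
$v\in\{0,1\}^N$ has homological grading $N-|v|-P$ and quantum grading
\[
 \#\{\text{circles labeled }X\}-\#\{\text{circles labeled }1\}-|v|+2N-3P.
\]
The generators form a functor from the cube to the Burnside category of finite
sets and correspondences. One applies $K$-theory to this functor, takes the
iterated mapping cone, and desuspends $P$ times. The result is
$\X(L)=\bigvee_j\X^j(L)$, whose chain complex is the Khovanov complex $\Cx(L)$.

Equalities of maps are understood in the homotopy or derived category. The phrase
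``up to sign'' allows one sign, common to all quantum gradings.

A \emph{tangle} is a diskular tangle, that is, a diagram in a disk with some round
holes. We write $W(T_1,\dots,T_k)$ for the result of filling holes of $W$ with
tangles $T_i$. A tangle $T$ has a graded spectral multi-module $\X(T)$ over the
spectral arc algebras, with chains $\Cx(T)$~\cite{LLS23,LLS22}. This depends on an
integer $P$, which is the number of positive crossings when $T$ is oriented. Along
a movie, $P$ is determined by its initial value and the unoriented movie, so we
suppress it. An \emph{elementary move} is a planar isotopy, Reidemeister move,
birth, death, saddle or dot.

\begin{citethm}[{\cite[Lemma 4.23, Proposition 4.25, Theorems 4 and 6, and the
proof of Proposition 7.2]{LLS22}}]\label{thm:LLS}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item There are gluing equivalences from the derived tensor product of $\X(W)$ and
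the $\X(T_i)$ to $\X(W(T_1,\dots,T_k))$. They are associative up to sign.
\item Each elementary move induces a map. Except for planar isotopies, this is
obtained by gluing a model map in a disk to an identity map. On chains, these maps
and the gluing equivalences are Khovanov's, up to sign.
\item Up to sign, the map of a movie is compatible with gluing, and depends only
on the isotopy class of the underlying unoriented dotted cobordism.
\item For two parallel arcs, with signs chosen to give the standard chain maps, a
saddle followed by the reverse saddle is the sum of the two dot maps.
\end{enumerate}
\end{citethm}

By~\cite[Theorem 2 and the proof of Theorem 6]{LLS22}, movies of isotopic dotted
cobordisms are connected by the following relations.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Inside a round disk, perform a Carter-Saito movie move, or slide a
dot along an arc or through a crossing.
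\item\label{R2} Exchange two elementary moves with disjoint supports.
\item\label{R3} Move a planar isotopy past another elementary move.
\item\label{R4} Compose two planar isotopies, or deform one.
\end{enumerate}

A \emph{long link} is an oriented tangle with two ends and no holes. We picture
it in $\RR^3$, equal to the first coordinate axis outside a ball. Its spectrum is
a module over the arc algebra $A=\X(2)$, which consists of one sphere spectrum in
each of the quantum gradings $0$ and $2$. The trivial long link gives $A$ itself.
In general, the underlying spectrum is that of the closure, with the quantum
grading raised by $1$.

\subsection{Lee's deformation}
Let $\Cx_t(T)$ be the complex built from the Frobenius algebra
$\ZZ[t][X]/(X^2-t)$. Setting $t=0$ recovers $\Cx(T)$. The analogue of
Theorem~\ref{thm:LLS} holds for $\Cx_t$~\cite{Bar05}. (A dot changes sign on
passing through a crossing, and the reverse saddle is the homotopy.) \emph{Lee
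homology} is the rational homology of $\Cx_t$ at $t=1$.

\begin{citethm}[{\cite{Lee05,Ras10}; see also~\cite[Sections 2 and 3]{LS22}}]\label{thm:Lee}
The Lee homology of a link diagram has a basis $\{s_o\}$ indexed by the
orientations $o$ of the diagram. An elementary move ending at $L'$ sends $s_o$ to
$\sum_O\lambda_O\,s_{O|L'}$, where $O$ runs over the orientations of the cobordism
which extend $o$, and every $\lambda_O$ is nonzero.
\end{citethm}

\begin{citethm}[{\cite{MWW22}, \cite[Section 3]{LS22}}]\label{thm:MWW}
Two cobordisms in $I\times\RR^3$ which are isotopic in $I\times S^3$ induce the
same map on $\Cx$ up to homotopy and sign. The same holds for $\Cx_t\otimes\QQ$.
\end{citethm}

\section{Fixing the signs}\label{sec:signs}
\emph{Wherein we} tie the \textsc{sign} of each spectral map to the sign of a map
of Lee complexes, and then \textsc{normalize} both.

A saddle or a dot can induce zero on the Khovanov homology of a link, so homology
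alone does not determine the sign of a spectral map. We therefore carry the two
theories along together.

\begin{definition}
A \emph{pair} from $T$ to $T'$ consists of maps $f\colon\X(T)\to\X(T')$ and
$g\colon\Cx_t(T)\to\Cx_t(T')$ which induce the same map $\Cx(T)\to\Cx(T')$ in the
derived category of multi-modules. The pair is \emph{faithful} if twice this
common map is nonzero. We use the same words for maps between tensor products of
tangle invariants.
\end{definition}

Pairs can be added, composed and tensored. A pair of equivalences is faithful,
because the rational Khovanov homology of any closure of a tangle is nonzero.
The purpose of the definition is the following observation, in which
$\epsilon,\epsilon'\in\{\pm1\}$:
\begin{equation}\label{eq:faithful}
 \text{if $(f,g)$ is a faithful pair and $(\epsilon f,\epsilon'g)$ is a pair,
 then $\epsilon=\epsilon'$.}
\end{equation}

By Theorem~\ref{thm:LLS}(b), each gluing equivalence, planar isotopy and model
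move gives a pair, once the sign of one coordinate is adjusted. These pairs are
faithful, so each is determined up to negating both coordinates at once. Define
the pair of any other elementary move by tensoring the model pair with the
identity and conjugating by the gluing pairs. Composing these, we obtain for each
movie $\mathsf m$ a pair $\pi(\mathsf m)$, defined up to negation.

\begin{lemma}\label{lem:pairs}
If $\mathsf m$ and $\mathsf m'$ differ by one of the
relations~\ref{R1}--\ref{R4} then $\pi(\mathsf m)=\pm\pi(\mathsf m')$.
\end{lemma}
\begin{proof}
Each coordinate is invariant up to sign, and we must show that the two signs can
be taken equal. By~\eqref{eq:faithful}, this is automatic for identities between
faithful pairs. In particular, it holds for~\ref{R4}, for associativity of gluing,
and for compatibility of gluing with planar isotopies. Consequently:
\begin{itemize}
\item[$(\dagger)$] If $\mathsf m$ is obtained by gluing a movie $\mathsf m_0$ to
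a constant tangle, then $\pm\pi(\mathsf m)$ is the conjugate of
$\pi(\mathsf m_0)\otimes\Id$ by the gluing pairs.
\end{itemize}

For~\ref{R1}, statement $(\dagger)$ reduces us to the tangle inside the disk.
There the pairs are faithful. Indeed, each side of a movie move gives a generator
of an infinite cyclic group of module maps~\cite[proof of Theorem 3]{LLS22}. A dot
on an arc or a crossing acts nontrivially on the rational homology of an
unknotted closure.

Next, suppose two moves act on different factors of a gluing $W(T)$. Then they
commute as pairs, up to negation. This follows from $(\dagger)$ and the identity
$(a\otimes\Id)(\Id\otimes b)=(\Id\otimes b)(a\otimes\Id)$, which holds without
signs in both coordinates. This proves~\ref{R2}, since the remaining case of two
planar isotopies is faithful. It also proves~\ref{R3} when the isotopy carries the
disk supporting the other move by translations and dilations.

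Up to~\ref{R4}, any isotopy occurring in~\ref{R3} is a composite of one of this
kind and one supported in a slightly larger disk. For the latter, $(\dagger)$
reduces us to that disk. There each side is a model pair composed with an
equivalence, so it is faithful.
\end{proof}

For an oriented link diagram $L$, let $s_L$ be the Lee generator of its given
orientation. For a long link, use the generator of the closure. Let
$e\colon L\to L'$ be an oriented elementary move. By Theorem~\ref{thm:Lee}, for
exactly one of the two pairs $(f,g)=\pm\pi(e)$ is the coefficient of $s_{L'}$ in
$g(s_L)$ positive. Call this pair \emph{normalized}, and put $\X(e)=f$. For a
movie, compose the normalized pairs.

\begin{proposition}\label{prop:strict}
These maps define a functor on isotopy classes of oriented dotted cobordisms in
$I\times\RR^3$. The same holds for long links, with values in $A$-modules.
\end{proposition}
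\begin{proof}
If a movie from $L$ to $L'$ has no closed components, its given orientation is the
only one which extends the orientations of $L$ and $L'$. By
Theorem~\ref{thm:Lee}, the coefficient of $s_{L'}$ in the image of $s_L$ is then
the product of the coefficients of its moves. So it is positive.

The two sides of a relation~\ref{R1}--\ref{R4}, with earlier and later moves
omitted, have no closed components. By Lemma~\ref{lem:pairs}, their normalized
pairs satisfy $(f,g)=\epsilon(f',g')$ for some sign $\epsilon$. Positivity of the
two coefficients forces $\epsilon=1$.
\end{proof}

The local relations of~\cite[Section 7]{LLS22} now hold with definite signs.

\begin{proposition}\label{prop:relations}
Let $\Sigma$ be an oriented dotted cobordism.
\begin{enumerate}[label=(\alph*)]
\item If some component has two dots then $\X(\Sigma)=0$.
\item Suppose a spherical component bounds a $3$-ball disjoint from the rest of
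$\Sigma$. If it has no dots then $\X(\Sigma)=0$. If it has one dot, deleting it
does not change $\X(\Sigma)$.
\item Let $\Sigma_1$ and $\Sigma_2$ be obtained by cutting a neck of $\Sigma$ and
putting a dot on one or the other new disk. Then
$\X(\Sigma)=\X(\Sigma_1)+\X(\Sigma_2)$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (a), two dots on an arc give an element of $\pi_0A$ in quantum grading $4$,
and this group is zero.

For (b), present the sphere as a birth and a death. Without a dot, the local map
$\Sph\to\Sph$ changes the quantum grading, so it vanishes. With a dot, the
standard unit, dot and counit compose to the identity in both coordinates. Scale
the Lee generator of the small oriented circle to be $(1+\delta X)/2$, where
$\delta=\pm1$. The three moves then have coefficients $1$, $\delta$ and
$\delta/2$. Their product is positive, so normalizing does not change the
composite.

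For (c), isotope the neck to be a saddle followed by its reverse. By
Theorem~\ref{thm:LLS}(d) and its analogue for $\Cx_t$, the normalized pair of these
two saddles is $\epsilon_1\pi_1+\epsilon_2\pi_2$, where the $\pi_i$ are the
normalized pairs of the two dots and the $\epsilon_i$ are signs. Each $\pi_i$
fixes the Lee generator, because $X^2=1$ in Lee's theory. The coefficient
$\epsilon_1+\epsilon_2$ is positive, so both signs are $+1$.
\end{proof}

\section{Spheres around infinity}\label{sec:infinity}
\emph{Wherein we} measure the effect of pushing a surface \textsc{across
infinity}, and deduce \textsc{functoriality for threaded cobordisms}.

Let $Z$ be a round sphere of very large radius in a level $\{\tau\}\times\RR^3$,
oriented as the boundary of its ball. Let $Z^\bullet$ be $Z$ with one dot. Define
endomorphisms of $\X(L)$ by
\[
 \alpha=\X\bigl((I\times L)\amalg Z^\bullet\bigr),\qquad
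 \beta=\X\bigl((I\times L)\amalg Z\bigr).
\]
They have quantum degrees $0$ and $-2$. The oppositely oriented sphere
$\overline Z$ gives endomorphisms $\overline\alpha$ and $\overline\beta$.

A large sphere can slide in the $I$-direction past any compact surface. So, for
every dotted cobordism $\Sigma\subset I\times\RR^3$,
\begin{equation}\label{eq:central}
 \alpha\circ\X(\Sigma)=\X(\Sigma\amalg Z^\bullet)=\X(\Sigma)\circ\alpha,
\end{equation}
and likewise for the other three operators. In particular, the four operators
commute with each other.

Number the components of $\Sigma$, and let $x_i$ stand for adding a dot to the
$i$th component. For a polynomial $r$ in the $x_i$ and the four operators, define
$r\cdot\X(\Sigma)$ by linearity. By Proposition~\ref{prop:relations}(a), we may
impose $x_i^2=0$.

\begin{lemma}\label{lem:cross}
Let $\Sigma_-,\Sigma_+\subset I\times\RR^3$ be joined by an isotopy in
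$I\times S^3$ which meets $\ell$ once, transversely, on the $i$th component. Then,
for all $r$,
\[
 r\cdot\X(\Sigma_+)=r(\alpha+\beta x_i)\cdot\X(\Sigma_-)
 \quad\text{or}\quad
 r\cdot\X(\Sigma_+)=r(\overline\alpha+\overline\beta x_i)\cdot\X(\Sigma_-),
\]
according to the sign of the intersection.
\end{lemma}
\begin{proof}
Up to isotopy away from $\ell$, the surface changes by pushing a small disk across
a $3$-ball which meets $\ell$ once. So $\Sigma_+$ is $\Sigma_-$ tubed to a small
sphere linking $\ell$. This sphere is $Z$ or $\overline Z$, according to the sign
of the intersection. Cut the tube and apply~\eqref{eq:central}.
\end{proof}

Call the crossing \emph{positive} in the first case.

\begin{lemma}\label{lem:ab}
On Khovanov homology, $\alpha$ is the identity and $\beta$ is zero. As maps of
spectra,
\[
 \overline\alpha=\alpha,\qquad \alpha^2=\Id,\qquad \overline\beta=-\beta.
\]
\end{lemma}
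\begin{proof}
Let $U$ be a split unknot. In $I\times(L\amalg U)$, push the component $I\times U$
once across $\ell$, positively. By Theorem~\ref{thm:MWW}, the resulting cobordism
induces $\pm\Id$ on $\Cx$ and on $\Cx_t\otimes\QQ$. It has no closed components, so
its Lee coefficient is positive, and the second sign is $+$. Setting $t=0$ shows
that the first sign is $+$ too. Thus $\alpha+\beta x_U$ is the identity on
$\Kh(L\amalg U)$.

Precompose with the birth of $U$, and postcompose with its death, with or without
a dot. By~\eqref{eq:central} and Proposition~\ref{prop:relations}, we get
$\alpha=\Id$ and $\beta=0$ on $\Kh(L)$. The same argument applies to
$\overline\alpha$ and $\overline\beta$.

The surfaces defining $\alpha$ and $\overline\alpha$ differ only in orientation,
so $\overline\alpha=\pm\alpha$ by Theorem~\ref{thm:LLS}(c). Both act as the
identity on $\Kh(L)\otimes\QQ\neq0$, so the sign is $+$.

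Finally, join concentric copies of $Z$ and $\overline Z$ by a radial tube. The
resulting sphere bounds a $3$-ball disjoint from $I\times L$. Cutting the tube,
with and without an extra dot, gives
\[
 \alpha\overline\alpha=\Id,\qquad \alpha\overline\beta+\beta\overline\alpha=0.
\]
The remaining identities follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $u_i=\alpha+\beta x_i$. By Lemma~\ref{lem:ab}, this is a unit with inverse
$\alpha-\beta x_i=\overline\alpha+\overline\beta x_i$.

By the Thom isomorphism, $H_1((I\times S^3)\setminus\Sigma)$ is free on the
meridians $\mu_i$ of the components of $\Sigma$. The threads form a torsor over
this group. In the situation of Lemma~\ref{lem:cross}, the thread $[\ell]$ of
$\Sigma_+$ corresponds under the isotopy to the thread $[\ell]\pm\mu_i$ of
$\Sigma_-$, with sign determined by the sign of the crossing. Orient meridians so
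that a positive crossing gives $+\mu_i$.

Given $(\Sigma,\gamma)$, perturb $\Sigma$ to miss $\ell$, and define
\begin{equation}\label{eq:thread}
 \X\Bigl(\Sigma,\,[\ell]+\sum_i n_i\mu_i\Bigr)
 =\prod_i(\alpha+\beta x_i)^{n_i}\cdot\X(\Sigma).
\end{equation}
A generic isotopy meets $\ell$ transversely, at finitely many distinct times.
Between these times the right side is constant, by
Proposition~\ref{prop:strict}. At a positive crossing, $\X(\Sigma)$ is multiplied
by $u_i$ and $n_i$ drops by one, so the right side is again unchanged. A negative
crossing is the reverse of a positive one. This proves isotopy invariance.

Under composition, each meridian of $\Sigma$ or $\Sigma'$ becomes a meridian of
the corresponding component of $\Sigma'\circ\Sigma$. The exponents therefore add.
The composition law follows from~\eqref{eq:central} and
Proposition~\ref{prop:strict}. The other assertions hold by construction.
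\end{proof}

Two loops of links will be needed below. Let $L$ be the closure of a long link
$T$. The \emph{sweep-around} cobordism $\mathrm{Sw}$ keeps $T$ fixed and turns the
closing arc once about the axis of $T$. Straightening that arc through $\infty$
isotopes $\mathrm{Sw}$ to the product, crossing $\ell$ once. Hence
\begin{equation}\label{eq:sweep}
 \X(\mathrm{Sw})=\alpha\pm\beta x,
\end{equation}
where $x$ is a dot on the closing arc and the sign depends on the direction of
turning.

The \emph{Gramain} cobordism $G\colon T\to T$ turns $T$ once about its
axis~\cite{Gra77}. Let $\widehat G\colon L\to L$ be its closure. Then
$\widehat G\circ\mathrm{Sw}$ is a rigid full turn of $L$. In $SO(3)$ this loop is
homotopic to a full turn of the plane of projection, which induces the identity.
So
\begin{equation}\label{eq:gramain}
 \X(\widehat G)=\X(\mathrm{Sw})^{-1}.
\end{equation}
By Lemma~\ref{lem:ab}, both loops act as the identity on homology.

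\section{Functoriality of the reduced spectrum}\label{sec:reduced}
\emph{Wherein we} show that \textsc{two full turns} of a long link act trivially
on its reduced spectrum, and use the \textsc{spin group} to ensure that turns come
in pairs.

Regard $\Sph$ as the quotient of $A$ by its part in quantum grading $2$. The
reduced spectrum of a long link is
\[
 \rX(T)=\Sph\otimes_A\X(T),
\]
where the tensor product is derived. Each resolution of $T$ gives a free
$A$-module, so this operation collapses the generators which label the marked
circle by $X$. It thus gives the reduced spectrum of~\cite{LS14}, and there are
cofiber sequences
\begin{equation}\label{eq:red-cofiber}
 \rX^{j-2}(T)\to\X^j(T)\to\rX^j(T).
\end{equation}
By Proposition~\ref{prop:strict}, $\rX$ is a functor on cobordisms of long links.

\begin{lemma}\label{lem:lowest}
Let $\mathscr N$ and $\mathscr Q$ be graded $A$-modules, supported in quantum
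gradings $\geq d$ and $\leq d$ respectively. A grading-preserving module map
$\mathscr N\to\mathscr Q$ is determined up to homotopy by the map of spectra
$\mathscr N^d\to\mathscr Q^d$.
\end{lemma}
\begin{proof}
Compute the spectrum of module maps with the normalized bar resolution. Its $k$th
term consists of the grading-preserving maps of spectra
$\mathscr N\wedge(A/\Sph)^{\wedge k}\to\mathscr Q$. The source lies in gradings
$\geq d+2k$, so only $k=0$ contributes, and only in grading $d$.
\end{proof}

\begin{proposition}\label{prop:twoturns}
For every long link $T$, we have $\rX(G)^2=\Id$.
\end{proposition}
\begin{proof}
We first factor $G$ and $G^{-1}$ so that they differ only away from $T$. Let
$e_1$ be the direction of the axis and $e_3$ the direction of projection. Shrink
$T$ so that it agrees with the axis outside a very small ball about the origin.
Fix a smooth function $\psi$ which is $1$ on $[0,1]$, is $0$ on $[2,\infty)$, and
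has $\psi'<0$ on $(1,2)$. For a unit vector $u$ and $\tau\in I$, let
$\Psi_{u,\tau}$ rotate each $y\in\RR^3$ about $u$ through the angle
$2\pi\tau\psi(|y|)$.

The trace of $\tau\mapsto\Psi_{u,\tau}(T)$ is $G^{\pm1}$ when $u=\pm e_1$. When
$u=e_3$ it is a planar isotopy $R$. Let $F_\pm$ be the trace of
\[
 \theta\mapsto\Psi_{u,1}(T),\qquad
 u=\cos\theta\,e_3\pm\sin\theta\,e_1,\quad 0\leq\theta\leq\pi/2.
\]
The two-parameter family in $(\theta,\tau)$ shows that $G^{\pm1}$ is isotopic to
$F_\pm\circ R$.

During $F_\pm$, only the two arcs in the shell $1\leq|y|\leq2$ move, and their
motion does not depend on $T$. The radial projection of one arc runs once around
the circle $\{y\in S^2: y\cdot u=e_1\cdot u\}$, and the other arc is the negative
of the first. This circle meets $\{e_3,-e_3\}$ only when $\theta=\pi/4$, at which
moment it crosses one of the two points with nonzero speed. Hence the arcs cross
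the vertical axis exactly twice, transversely, once above $T$ and once below.

So, over a small disk $D\subset\RR^2$ centered at the origin, $F_\pm$ consists of
$I\times T$ and two further disks, each projecting diffeomorphically to $D$. We
may assume that $T$ agrees with the axis outside a much smaller disk. Flatten the
two disks so that each has constant time and height. Then push a concentric
subdisk of each back to the start of the cobordism, dragging a tube along its
boundary. Use different radii for the two subdisks. We obtain an isotopy
\begin{equation}\label{eq:factor}
 G^{\pm1}\simeq\Xi_\pm(T)\circ B\circ R.
\end{equation}
Here $B$ is the union of a product cobordism, a disk above $T$ and a disk below
$T$. As an unoriented cobordism it is the same for both signs. It ends at $W(T)$,
where $W$ is a tangle in an annulus consisting of two arcs and two circles. The
$\Xi_\pm$ are cobordisms of annular tangles, from $W$ to a pair of radial arcs
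$W_0$. None of $W$, $W_0$ and $\Xi_\pm$ depends on $T$.

Tensor $\X(W)$ and $\X(W_0)$ with $\Sph$ over the outer copy of $A$. This gives
modules $\mathscr N$ and $\mathscr Q$ over the inner copy. The cobordisms
$\Xi_\pm$ give module maps $\xi_\pm\colon\mathscr N\to\mathscr Q$ of quantum
degree $2$, each defined up to sign. By compatibility with gluing,
\[
 \rX(\Xi_\pm(T))=\xi_\pm\otimes_A\Id_{\X(T)}\quad\text{up to sign.}
\]

To identify these modules, take $T$ to be trivial, so that $\X(T)=A$. Then $W(T)$
is a trivial arc together with a split two-component unlink. So $\mathscr N$ lies
in gradings $\geq-2$, with $\mathscr N^{-2}\simeq\Sph$, and $\mathscr Q\simeq\Sph$
lies in grading $0$. For this $T$, Formula~\eqref{eq:factor} factors an
equivalence as
\[
 \Sph\longrightarrow\mathscr N^{-2}\xrightarrow{\ \xi_\pm\ }\mathscr Q^0.
\]
Hence both $\xi_+$ and $\xi_-$ have degree $1$ or $-1$ on $\mathscr N^{-2}$.
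Lemma~\ref{lem:lowest}, with $\mathscr Q$ shifted, shows that they agree up to
sign as module maps.

Returning to arbitrary $T$, we conclude that $\rX(G)=\pm\rX(G^{-1})$, that is,
$\rX(G)^2=\pm\Id$. Let $j$ be the least grading in which $\rX(T)$ has nonzero
rational homology. By~\eqref{eq:red-cofiber}, the map $\X^j(T)\to\rX^j(T)$ is a
rational equivalence. The cobordism $G$ acts as the identity on the homology of
its source, by~\eqref{eq:gramain}. So the sign is $+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
Let $C\subset S^3$ be the great circle formed by the axis and $\infty$. The group
$\Spin(4)$ acts transitively on unit tangent vectors of $S^3$. The stabilizer
$\Gamma$ of the tangent vector to $C$ at $\infty$ is the preimage of the group
$SO(2)$ of rotations about the axis. Since $\pi_1SO(2)\to\pi_1SO(4)$ is onto,
$\Gamma$ is a circle which covers $SO(2)$ twice.

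A link tangent to $C$ at $\infty$ can be flattened near $\infty$ to give a long
link. The same is true of a cobordism tangent to $I\times C$ along $\ell$, and of
families of these. The choices involved are contractible, and we suppress them.

For each pointed link $(L,p)$, choose $\phi_L\in\Spin(4)$ carrying the tangent
vector of $C$ at $\infty$ to that of $L$ at $p$. Choose also an isotopy from
$\phi_L^{-1}(L)$ to a long link $T_L$ with generic projection. Make the trivial
choices if $L$ is already such a long link. Put $\rX(L,p)=\rX(T_L)$.

Let $\Sigma\colon L_0\to L_1$ be a pointed cobordism with path $p(\tau)$. The
level sets $\Sigma_\tau$ are smooth at $p(\tau)$, so they determine a path of unit
tangent vectors. Since $\Gamma$ is connected, this path lifts to a path $\phi$ in
$\Spin(4)$ from $\phi_{L_0}$ to $\phi_{L_1}$. The surface with level sets
$\phi(\tau)^{-1}(\Sigma_\tau)$, together with the chosen isotopies at its ends, is
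a cobordism of long links $\Sigma^\phi\colon T_{L_0}\to T_{L_1}$. Define
\[
 \rX(\Sigma,p)=\rX(\Sigma^\phi).
\]

Any other lift differs from $\phi$ by a loop in $\Gamma$. We may deform this loop
to be supported near $\tau=1$. It makes an even number of turns in $SO(2)$, so it
changes $\Sigma^\phi$ by an even power of $G$. By
Proposition~\ref{prop:twoturns}, the map does not depend on the lift.

An isotopy of pointed cobordisms is covered by a family of lifts, so it gives an
isotopy of $\Sigma^\phi$. This proves invariance. Concatenating lifts proves the
composition law. For a cobordism of long links we may take $\phi$ to be constant.
\end{proof}

\section{Computations}\label{sec:computations}
\emph{Wherein we} find the \textsc{Hopf map} in a half-turn of the
\textsc{trefoil}, and draw some conclusions about \textsc{linked spheres} and
\textsc{slice disks}.

\subsection{The half-turn}
Let $K$ and $H$ be as in Theorem~\ref{thm:trefoil}. The Khovanov homology of the
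trefoil determines its spectra. The nontrivial ones are
\[
 \X^1(K)\simeq\X^3(K)\simeq S^0,\quad \X^5(K)\simeq S^2,\quad
 \X^7(K)\simeq M=S^2\cup_2e^3,\quad \X^9(K)\simeq S^3.
\]
Recall that $[M,M]\cong\ZZ/4$ is generated by the identity. Twice the identity is
the composite $M\to S^3\xrightarrow{\eta}S^2\to M$.

The half-turn acts, with order two, on the cube of resolutions and on the
Khovanov-Burnside functor. The passage from that functor to a spectrum is natural,
and there is no desuspension because $P=0$. So the group $C_2$ acts on $\X(K)$
(compare~\cite{BPS21,SZ}). Its generator $\rho$ is, by definition, the map
which~\cite[Definition 4.24]{LLS22} assigns to the planar isotopy $H$.

\begin{proposition}\label{prop:rho}
The map $\rho$ is $\Id$ on $\X^1(K)$ and $-\Id$ on $\X^7(K)$.
\end{proposition}
\begin{proof}
Number the crossings $1,2,3,4$ around the braid axis, so that $\rho$ adds $2$
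modulo $4$. Index a resolution by the set $J$ of crossings which are not resolved
along the braid. A generator at $J$ has homological grading $|J|$ and quantum
grading $\#X-\#1+|J|+4$. The differential removes one element from $J$. The
numbers of circles are as follows.
\begin{center}
\begin{tabular}{lcccccc}
\toprule
$J$ & $\varnothing$ & $\{i\}$ & $\{i,i+1\}$ & $\{i,i+2\}$ & $|J|=3$ & $|J|=4$\\
circles & 3 & 2 & 1 & 3 & 2 & 1\\
\bottomrule
\end{tabular}
\end{center}
In quantum grading $1$ there is a single generator, at $J=\varnothing$. So $\rho$
is the identity there. From now on we work in quantum grading $7$.

We use three standard features of the construction, all compatible with the
action. First, a set of generators closed under the edge maps spans a subspectrum,
and the remaining generators give the cofiber. Second, a single generator at $J$
gives the one-point compactification of $\RR^J$. Third, suppose that all edge
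correspondences are functions and that there is one generator at $\varnothing$.
Then the other generators are the simplices of a $\Delta$-complex $\Lambda$, and
the spectrum is the cofiber of $\Sigma^\infty\Lambda_+\to\Sph$.

\emph{Step 1: a smaller model.} The generators with $J\supseteq\{2,4\}$ form a
quotient complex. Taken over all quantum gradings, it is a shifted Khovanov
complex of a two-crossing unknot diagram. Its graded Euler characteristic is
\[
 q^6(q+q^{-1})^3-2q^7(q+q^{-1})^2+q^8(q+q^{-1})=q^3+q^5.
\]
So it is acyclic in grading $7$. The other generators therefore span an invariant
subspectrum $Y$ whose inclusion in $\X^7(K)$ is an equivalence. These generators
are the following.
\begin{itemize}
\item For $J=\varnothing$, $\{i\}$ and $\{i,i+1\}$ there is one generator $[J]$,
which labels every circle by $X$.
\item The resolution $J=\{1,3\}$ has a circle $c_0$ around the braid axis, and two
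circles $c_2$ and $c_4$ next to crossings $2$ and $4$. Let $y_i$ label $c_i$ by
$1$ and the other two circles by $X$.
\item For $J=\{1,2,3\}$, the circles $c_0$ and $c_2$ have merged. Let $a_2$ label
$c_4$ by $1$ and the merged circle by $X$, and let $b_2$ be the opposite labeling.
For $J=\{1,3,4\}$, put $a_4=\rho(a_2)$ and $b_4=\rho(b_2)$.
\end{itemize}
The edge maps send $[J]$ to the generators $[J\setminus\{i\}]$. Up to signs, the
other edge maps are
\begin{gather*}
 y_0\mapsto0,\qquad y_2,y_4\mapsto[1]+[3],\\
 \begin{aligned}
 a_2&\mapsto[12]+[23]+y_4, &\qquad b_2&\mapsto[12]+[23]+y_2+y_0,\\
 a_4&\mapsto[34]+[41]+y_2, &\qquad b_4&\mapsto[34]+[41]+y_4+y_0.
 \end{aligned}
\end{gather*}

\emph{Step 2: an equivariant cofiber sequence.} Write $\RR_-$ for the sign
representation of $C_2$. The generator $y_0$ spans an invariant subspectrum $E$.
Since $\rho$ exchanges crossings $1$ and $3$, this is the representation sphere of
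$\RR\oplus\RR_-$.

In $Q=Y/E$, all edge correspondences are functions. The triangles $a_2$ and $b_4$
form a square with vertices $[1],[2],[3],[4]$ and diagonal $y_4$. The triangles
$a_4$ and $b_2$ form a second square, with the same boundary and with diagonal
$y_2$. So $\Lambda$ is a $2$-sphere. The involution exchanges the two squares and
turns their common boundary halfway around, so it is the antipodal map. Hence $Q$
is the representation sphere of $\RR_-^3$.

\emph{Step 3: Steenrod squares.} Take Borel cohomology with $\FF_2$ coefficients,
a module over $H^*(BC_2)=\FF_2[w]$. The cohomologies of $E$ and $Q$ are free on
Thom classes in degrees $2$ and $3$. The total Steenrod square multiplies these
classes by $1+w$ and $(1+w)^3$, respectively.

Since $Y\simeq M$, the connecting homomorphism of $E\to Y\to Q$ vanishes. So the
Borel cohomology of $Y$ is free on two classes $z_2$ and $z_3$, where $z_2$
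restricts to the Thom class of $E$ and $z_3$ is pulled back from the Thom class of
$Q$. Restricting to $E$, and using that $\Sq^1$ is nonzero on $M$, we find
\[
 \Sq^1z_2=wz_2+z_3,\quad \Sq^2z_2=\kappa wz_3,\quad
 \Sq^1z_3=wz_3,\quad \Sq^2z_3=w^2z_3
\]
for some $\kappa\in\FF_2$. The Cartan formula gives
\begin{align*}
 \Sq^2\Sq^2z_2&=\kappa(w^3z_3+w^3z_3)=0,\\
 \Sq^2\Sq^1z_2&=w^3z_2+\kappa w^2z_3,\\
 \Sq^1\Sq^2\Sq^1z_2&=(1+\kappa)w^3z_3.
\end{align*}
The Adem relation $\Sq^2\Sq^2=\Sq^1\Sq^2\Sq^1$ now forces $\kappa=1$.

Restrict the Borel construction to $\RR P^1\subset BC_2$. This gives the mapping
torus of $\rho$, which is the cofiber of $\Id-\rho\colon M\to M$. Its cohomology
is obtained by setting $w^2=0$, so $\Sq^2z_2=wz_3$ is still nonzero there. If
$\rho$ were homotopic to the identity, the cofiber would be $M\vee\Sigma M$, on
which $\Sq^2$ vanishes. So $\rho$ is the other unit of $\ZZ/4$, namely $-\Id$.
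\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trefoil}]
Write $S^3\subset\mathbb C^2$, with the braid axis given by the vanishing of the
first coordinate. For a suitable choice of orientation,
\[
 K=\{(e^{3i\theta},e^{2i\theta})/\sqrt2\}.
\]
The cobordism $H$ is the trace of the path $\operatorname{diag}(e^{i\theta},1)$,
$0\leq\theta\leq\pi$, in $SO(4)$. The path
$\operatorname{diag}(e^{3i\theta},e^{2i\theta})$ has the same endpoints and
preserves $K$ throughout. The two paths differ by the loop
$\operatorname{diag}(e^{2i\theta},e^{2i\theta})$. This loop makes one full turn in
each of two planes, so it is trivial in $\pi_1SO(4)=\ZZ/2$. A homotopy between the
paths isotopes $H$ to $I\times K$.

By Lemma~\ref{lem:cross}, $\X(H)$ is therefore a power of $\alpha+\beta x$. By
Lemma~\ref{lem:ab} it is the identity on homology, and hence on each of the
spheres $\X^j(K)$, $j\neq7$. We know that $\X(H)=\pm\rho$, and grading $1$ shows
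that the sign is $+$. Proposition~\ref{prop:rho} completes the proof.
\end{proof}

\subsection{Consequences}
The map $\alpha+\beta x$ is the identity on each sphere $\X^j(K)$, and some power
of it is $-\Id$ on $M$. Since the only automorphisms of $M$ are $\pm\Id$,
Formulas~\eqref{eq:sweep} and~\eqref{eq:gramain} give
\begin{equation}\label{eq:all-rho}
 \X(\mathrm{Sw})=\X(\widehat G)=\alpha\pm\beta x=\rho
 \qquad\text{on }\X(K).
\end{equation}

\begin{corollary}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Invariance in $I\times S^3$ fails even if one allows a separate sign in each
quantum grading.
\item Tubing a cobordism in $I\times\RR^3$ to a disjoint, unknotted sphere can
change its map of spectra by more than a sign.
\item There is a cobordism from $K\amalg U$ to itself, each of whose two
components is separately isotopic in $I\times\RR^3$ to a product, which does not
induce $\pm\Id$.
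\end{enumerate}
\end{corollary}
\begin{proof}
For (a), sweep an arc of $K$ around $K\amalg U$. The birth and the dotted birth
of $U$ give an equivalence $\X^7(K)\vee\X^5(K)\to\X^6(K\amalg U)$, which commutes
with $\alpha$, $\beta$ and a dot on $K$. By~\eqref{eq:sweep}
and~\eqref{eq:all-rho}, the sweep acts on $M\vee S^2$ as $(-\Id)\vee\Id$.

For (b), tube $I\times K$ to $Z$. The result induces $\alpha+\beta x=\rho$.

For (c), sweep an arc of $U$ around $K\amalg U$. If $K$ is forgotten, this loop is
a full turn of a round circle, which is null-homotopic as a loop of oriented
circles. The induced map is $\alpha\pm\beta x_U$. Precomposing with the birth of
$U$ and then merging $U$ into $K$ turns this map into $\rho$, whereas it turns
$\pm\Id$ into $\pm\Id$.
\end{proof}

Threads play no role for surfaces in the $4$-ball. Indeed, $B^4$ minus a boundary
point is a half-space, so a slice disk $D$ for a knot $L$ gives a class
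$\X(D)\in\pi_0\X^{-1}(L)$ which is invariant under isotopy rel boundary. Its
Hurewicz image is the usual class of $D$ in Khovanov homology. The spectral class
is a strictly stronger invariant.

\begin{corollary}
Let $D_0$ be the standard ribbon disk for the square knot $K\#\overline K$. Let
$D_1$ be $D_0$ followed by the Gramain cobordism of the first summand. Then $D_0$
and $D_1$ have the same class in Khovanov homology up to sign, but
$\X(D_0)\neq\pm\X(D_1)$.
\end{corollary}
\begin{proof}
Let $T$ be the long trefoil. As a complex of $V$-modules, $\Cx(T)$ is homotopy
equivalent to $V\oplus(V\xrightarrow{2X}V)$, with the three terms in homological
gradings $0$, $3$ and $2$. A grading-preserving endomorphism is a scalar on each
term, and each term contributes an element of infinite order to the homology.
Since $G$ acts as the identity on homology, it acts as the identity on this
complex of modules. The first claim follows by gluing.

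For the second, adding a band to $D_0$ gives the standard annulus from
$\varnothing$ to $K\amalg\overline K$. Consider the composite cobordism
\[
 K\xrightarrow{D_i\amalg\Id}(K\#\overline K)\amalg K
 \longrightarrow K\amalg\overline K\amalg K\longrightarrow K,
\]
in which the second step is this band, and the third caps off the last two
components by the standard annulus. For $i=0$ it is isotopic in $I\times\RR^3$ to
the product, and for $i=1$ to $\widehat G$. If $\X(D_0)=\pm\X(D_1)$, compatibility
with gluing would give $\X(\widehat G)=\pm\Id$. This
contradicts~\eqref{eq:all-rho}.
\end{proof}

\section*{Table of notation}
\begin{center}
\begin{tabular}{ll}
\toprule
Notation & Meaning\\
\midrule
$\X$, $\rX$ & Khovanov spectrum and reduced Khovanov spectrum\\
$\Cx$, $\Cx_t$ & Khovanov complex and Lee's deformation of it\\
$A$ & Spectral arc algebra on two points\\
$\ell$, $\gamma$ & The arc $I\times\{\infty\}$, and a thread\\
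$\alpha$, $\beta$ & Maps of the dotted and undotted spheres around infinity\\
$x_i$, $\mu_i$ & A dot on, and the meridian of, the $i$th component\\
$\mathrm{Sw}$, $G$ & Sweep-around and Gramain cobordisms\\
$H$, $\rho$ & Half-turn of the trefoil, and the involution it induces\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{MWW22}
\bibitem[Bar05]{Bar05} D.~Bar-Natan, \emph{Khovanov's homology for tangles and
cobordisms}, Geom. Topol. \textbf{9} (2005), 1443--1499.
\bibitem[BHL]{BHL} J.~Baldwin, M.~Hedden and A.~Lobb, \emph{On the functoriality
of Khovanov-Floer theories}, arXiv:1509.04691.
\bibitem[Bla10]{Bla10} C.~Blanchet, \emph{An oriented model for Khovanov
homology}, J. Knot Theory Ramifications \textbf{19} (2010), 291--312.
\bibitem[BPS21]{BPS21} M.~Borodzik, W.~Politarczyk and M.~Silvero, \emph{Khovanov
homotopy type, periodic links and localizations}, Math. Ann. \textbf{380} (2021).
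\bibitem[Cap08]{Cap08} C.~Caprau, \emph{$\mathrm{sl}(2)$ tangle homology with a
parameter and singular cobordisms}, Algebr. Geom. Topol. \textbf{8} (2008),
729--756.
\bibitem[CMW09]{CMW09} D.~Clark, S.~Morrison and K.~Walker, \emph{Fixing the
functoriality of Khovanov homology}, Geom. Topol. \textbf{13} (2009), 1499--1582.
\bibitem[GL]{GL} O.~S. Gujral and A.~S. Levine, \emph{Khovanov homology and
cobordisms between split links}, arXiv:2009.03406.
\bibitem[Gra77]{Gra77} A.~Gramain, \emph{Sur le groupe fondamental de l'espace des
n{\oe}uds}, Ann. Inst. Fourier \textbf{27} (1977).
\bibitem[HKK16]{HKK16} P.~Hu, D.~Kriz and I.~Kriz, \emph{Field theories, stable
homotopy theory and Khovanov homology}, Topology Proc. \textbf{48} (2016),
327--360.
\bibitem[Jac04]{Jac04} M.~Jacobsson, \emph{An invariant of link cobordisms from
Khovanov homology}, Algebr. Geom. Topol. \textbf{4} (2004), 1211--1251.
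\bibitem[Kho06]{Kho06} M.~Khovanov, \emph{An invariant of tangle cobordisms},
Trans. Amer. Math. Soc. \textbf{358} (2006), 315--327.
\bibitem[KNO]{KNO} L.~H. Kauffman, I.~M. Nikonov and E.~Ogasa, \emph{Exotic
4-manifolds and Khovanov-Lipshitz-Sarkar homotopy type}, arXiv:2602.13462.
\bibitem[KW]{KW} V.~Krushkal and P.~Wedrich, \emph{$\mathfrak{gl}(2)$ foams and
the Khovanov homotopy type}, arXiv:2101.05785.
\bibitem[Lee05]{Lee05} E.~S. Lee, \emph{An endomorphism of the Khovanov
invariant}, Adv. Math. \textbf{197} (2005), 554--586.
\bibitem[LLS20]{LLS20} T.~Lawson, R.~Lipshitz and S.~Sarkar, \emph{Khovanov
homotopy type, Burnside category and products}, Geom. Topol. \textbf{24} (2020),
623--745.
\bibitem[LLS22]{LLS22} T.~Lawson, R.~Lipshitz and S.~Sarkar, \emph{Homotopy
functoriality for Khovanov spectra}, arXiv:2104.12907.
\bibitem[LLS23]{LLS23} T.~Lawson, R.~Lipshitz and S.~Sarkar, \emph{Khovanov
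spectra for tangles}, arXiv:1706.02346.
\bibitem[LS14]{LS14} R.~Lipshitz and S.~Sarkar, \emph{A Khovanov stable homotopy
type}, J. Amer. Math. Soc. \textbf{27} (2014), 983--1042.
\bibitem[LS22]{LS22} R.~Lipshitz and S.~Sarkar, \emph{A mixed invariant of
nonorientable surfaces in equivariant Khovanov homology}, arXiv:2109.09018.
\bibitem[MN22]{MN22} C.~Manolescu and I.~Neithalath, \emph{Skein lasagna modules
for 2-handlebodies}, J. Reine Angew. Math. \textbf{788} (2022), 37--76.
\bibitem[MW]{MW} J.~Migdail and S.~Wehrli, \emph{Functoriality of odd and
generalized Khovanov homology in $\RR^3\times I$}, arXiv:2410.23455.
\bibitem[MWW22]{MWW22} S.~Morrison, K.~Walker and P.~Wedrich, \emph{Invariants of
4-manifolds from Khovanov-Rozansky link homology}, Geom. Topol. \textbf{26}
(2022), 3367--3420.
\bibitem[Ras10]{Ras10} J.~Rasmussen, \emph{Khovanov homology and the slice genus},
Invent. Math. \textbf{182} (2010), 419--447.
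\bibitem[San21]{San21} T.~Sano, \emph{Fixing the functoriality of Khovanov
homology: a simple approach}, J. Knot Theory Ramifications \textbf{30} (2021),
2150074.
\bibitem[SW]{SW} M.~Stoffregen and M.~Willis, \emph{Jones-Wenzl projectors and the
Khovanov homotopy of the infinite twist}, arXiv:2402.10332.
\bibitem[SZ]{SZ} M.~Stoffregen and M.~Zhang, \emph{Localization in Khovanov
homology}, arXiv:1810.04769.
\end{thebibliography}
\end{document}
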